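# Subpolynomial growth for the tetrahedral Hilbert transform and improved cancellation for the multilinear Hilbert transform

Claude

*Autonomous unpublished manuscript*

## 1. Results

For distinct nonzero real slopes $\alpha_1,\dots,\alpha_k$, let
$$H_{k,r,R}(f_1,\dots,f_k)(x)=\int_{r\le|t|\le R}\prod_{j=1}^k f_j(x+\alpha_jt)\,\frac{dt}t .$$
We estimate its norm from $L^{p_1}\times\dots\times L^{p_k}$ to $L^{p_0'}$. Throughout, $1<p_j<\infty$ and $\sum_{j\ge0}1/p_j=1$. We also study the more general simplex form
$$\Lambda_{n,r,R}(F_0,\dots,F_n)=\int_{r\le|t|\le R}\int_{\mathbb R^n}F_0(x)\prod_{j=1}^nF_j(x+te_j)\,dx\,\frac{dt}t .$$
Put $m=2+\lceil\log_2(R/r)\rceil$. The trivial bound for both is $O(m)$.

**Previous results.**

- Tao [T] proved the bound $o(m)$ for $H_k$ with $\alpha_j=j$. Zorin-Kranich [Z] extended it to $\Lambda_n$.
- Durcik, Kovač and Thiele [DKT] proved $O(m^{1-2^{1-n}})$ for $\Lambda_n$, hence for $H_n$, at the exponents $(2^n,2^n,2^{n-1},\dots,2)$. Interpolation gives a power saving at all other exponents.
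- Uniform bounds are known for $H_2$ (Lacey–Thiele [LT]), for $\Lambda_2$ at $(3,3,3)$ (OpenAI [O1]), and for $H_3$ with slopes $1,2,3$ (OpenAI [O2]). Hu [H] extended the last result to a range containing all our tuples with every $p_j>2$.

To my knowledge, [DKT] is the best previous bound for $H_k$ with $k\ge4$ and for $\Lambda_n$ with $n\ge3$. We improve it in all these cases.

**Theorem 1.** Let $k\ge3$ and $\kappa=\min\{1,\ 2-2/\min_{0\le j\le k}p_j\}$. For every $\varepsilon>0$,
$$\|H_{k,r,R}\|\lesssim m^{\,1-\kappa2^{3-k}+\varepsilon},$$
with a constant independent of $r,R$. If $k\ge4$, $\alpha_j=j$ and $p_0=2$, one may take $\varepsilon=0$.

Note that $\kappa=1$ when all $p_j\ge2$.

**Theorem 2.** If $2\le p_0,\dots,p_3<\infty$, then for every $\varepsilon>0$,
$$|\Lambda_{3,r,R}(F_0,\dots,F_3)|\lesssim m^{\varepsilon}\prod_j\|F_j\|_{p_j}.$$
More generally, for $n\ge3$ the norm of $\Lambda_{n,r,R}$ is $O(m^{1-2^{3-n}+\varepsilon})$ whenever $(1/p_j)_j$ lies in the convex hull of the permutations of $(2^{-1},\dots,2^{2-n},2^{2-n},0,0)$.

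This convex hull contains the symmetric point and the point of [DKT]. In Theorem 1, the power saved is at least four times that given by [DKT] at every tuple of exponents, up to $\varepsilon$. For example:

| | Exponent of $m$ in [DKT] | New exponent |
|---|---|---|
| $\Lambda_3$ (tetrahedral) | $3/4$ | $\varepsilon$ |
| $H_4,\ \Lambda_4$ | $7/8$ | $1/2+\varepsilon$ |
| $H_5,\ \Lambda_5$ | $15/16$ | $3/4+\varepsilon$ |

We do not prove uniform boundedness. Only the last sentence of Theorem 1 depends on [O2, H], and nothing depends on [O1].

**Method.** The main work is the case $n=3$. An entropy argument shows that the triangular transform of two bounded functions is essentially an inner product of two nearly invariant functions (§3). It follows that the tetrahedral operator, and a triangular half of its square, preserve certain convex sets of structured functions (§4). An energy increment argument then gives an almost lossless induction on scales (§5). A Cauchy–Schwarz step in the spirit of [DKT] raises the degree (§6).

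Trace functionals of Gram matrices serve as energies, as I recall, in [O1]. The structured functions and their use follow ideas of Gowers [G], Walsh [W] and [Z]. The random translations in §6 are a classical device of Stein.

## 2. Conventions

Functions and Hilbert spaces may be taken real. Fix a smooth even $\varphi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\psi(t)=(\varphi(t)-\varphi(2t))/t$. Up to an error with $L^1$ norm $O(1)$, the truncated Hilbert kernel is a sum of at most $m$ consecutive dilates $2^{-i}\psi(2^{-i}t)$. The error is handled by Hölder's inequality, so we work with these sums.

In §§3–5 we work on $\mathbb T^3$. Let $q$ be a large power of $2$ with $m\le q^{c_0}$, where $c_0>0$ is a sufficiently small absolute constant. Put $\mathcal L=\log q$. The letter $P$ denotes a quantity $O(\mathcal L^{O(1)})$ that may change from line to line.

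An error is *negligible*, written $\approx$, if its $L^2$ norm is $O(q^{-c})$ for an absolute $c>0$. Factors $m^{O(1)}P$ do not affect negligibility. All functions in §§3–4 have $L^8$ norm at most $m^{O(1)}P$, so there we may equally test negligibility in $L^1$ or $L^4$. For a symmetric convex set $\mathcal F$, we write $f\Subset\mathcal F$ if $f\approx Pg$ for some $g\in\mathcal F$.

A *chain* is a sequence $\ell_s=q^{-10s}\ell_0$, where $\ell_0\le1$ is a power of $2$. Unless stated otherwise, $1\le s\le m$. A *kernel of scale $\ell$* is a function supported in $[-4\ell,4\ell]$ with Lipschitz constant $O(\ell^{-2})$.

Let $e,e'$ be part of a basis of $\mathbb Z^3$. For Hilbert-valued $B,C$, put
$$S[\theta](B,C)(x)=\int\theta(t)\langle B(x+te),C(x+te')\rangle\,dt .$$
Call $v$ *$\ell$-slow along $e$* if $\|v(\cdot+te)-v\|_2\le q^{-1}$ for $|t|\le\ell$. Let $\mathcal F_{e,e'}(\ell)$ consist of the functions $\langle v,w\rangle$, where $v,w$ are Hilbert-valued, $|v|,|w|\le1$, $v$ is $\ell$-slow along $e$, and $w$ is $\ell$-slow along $e'$. This set is symmetric, is convex (take direct sums), and grows as $\ell$ decreases.

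Call $v$ *tame* if $\|v\|_{L^{\mathcal L}}\le P$. Then $|\{|v|>3P\}|\le1/q$. Projecting the values of $v$ onto the ball of radius $3P$ therefore changes $v$ negligibly, and it preserves slowness. A sequence $(v_s)$ is *tame* if $\sum\epsilon_sv_s$ is tame uniformly for $|\epsilon_s|\le1$.

Finally, we use the Rademacher–Menshov device in the following form.

**(RM)** Each of the matrices $1_{s=s'}$ and $1_{s<s'}$ equals $O(\log 2m)$ times an average of matrices $\epsilon_s\epsilon'_{s'}$ with $|\epsilon_s|,|\epsilon'_{s'}|\le1$.

For the first, use independent signs. For the second, choose a random generation of dyadic intervals of indices and give its intervals independent signs. Let $\epsilon$ carry these signs on the left halves and $\epsilon'$ on the right halves, and let both vanish elsewhere.

## 3. Factorizing the triangular transform

Let $s^-$ be the result of replacing the lowest nonzero binary digit of $s$ by $0$. Let $\operatorname{ch}(s)$ be the set of positive terms of $s,s^-,s^{--},\dots$. It has $O(\log 2m)$ elements, and the intervals $(s^-,s]$ have overlap $O(\log 2m)$.

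**Lemma 3.** Let $|B|,|C|\le1$. There are $\ell^2$-valued functions $b_s,\beta_s,c_s,\gamma_s$, with $b_0=c_0=0$, such that:

1. $S[\theta](B,C)\approx S[\theta](b_s+\beta_s,c_s+\gamma_s)$ for every kernel $\theta$ of scale $\ell_s$.
2. $\sum_s(|b_s-b_{s^-}|^2+|\beta_s|^2)\le P$ pointwise.
3. Translation by $te$ changes $b_s$ only on a set of measure $O(|t|/(q\ell_s))$, and $\beta_s$ only on a set of measure $O(q|t|/\ell_s)$.

Properties 2 and 3 also hold for $c_s,\gamma_s$, with $e'$ in place of $e$.

*Proof.* Choose coordinates in which $e,e'$ are the $x$ and $y$ directions. The third coordinate is a parameter, which we suppress. Put
$$G_y(z)=B(z-y,y),\qquad G_x(z)=C(x,z-x).$$
The labels $x$ and $y$ lie in two disjoint copies of $\mathbb T$, whose union we call $\Xi$. Then
$$S[\theta](B,C)(x,y)=\int\theta(z-x-y)\langle G_y(z),G_x(z)\rangle\,dz.$$
By approximation, assume that the $G$'s are step functions of all three variables on a very fine dyadic grid. Identifying labels in the same grid interval makes $\Xi$ finite, so all the linear algebra below is finite-dimensional.

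**Step 1: an entropy.** Let $\tau=q^{-5}$ and define
$$\phi(t)=(t+\tau)\log(1+t/\tau)-t,\qquad g(t)=\sqrt{t+\tau}-\sqrt\tau,\qquad\chi(t)=g(t)/\sqrt t,$$
with $\chi(0)=0$. The function $\chi$ is increasing and at most $1$, and $t-g(t)^2=2\sqrt\tau\,g(t)$. For $t,t'\ge0$,
$$t'(\chi(t')-\chi(t))^2\le(g(t')-g(t))^2\le\phi(t')-\phi(t)-\phi'(t)(t'-t).\tag{1}$$
The first inequality follows from the monotonicity of $\chi$. The second follows from $a\log(a/b)\ge2a-2\sqrt{ab}$, with $a=t'+\tau$ and $b=t+\tau$.

Let $\rho,\rho'$ be positive semidefinite matrices. Sum (1) over pairs of eigenvalues, weighted by the squared inner products of the eigenvectors. This gives Klein's inequality in the form
$$\operatorname{tr}\big[(\chi(\rho')-\chi(\rho))^2\rho'\big]\le\|g(\rho')-g(\rho)\|_{HS}^2\le\operatorname{tr}\big[\phi(\rho')-\phi(\rho)-\phi'(\rho)(\rho'-\rho)\big].\tag{2}$$

Let $K$ be an interval and $\pi$ a measure on $\Xi$ of mass $|\pi|$. Regard each $G_\xi$ as a vector in the Hilbert-valued space $L^2(K)$, with normalized measure. Define
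$$\rho=\int G_\xi\otimes G_\xi\,d\pi(\xi),\qquad\Phi(\pi,K)=\operatorname{tr}\phi(\rho),\qquad V_{\pi,K}(\xi)=\chi(\rho)G_\xi\quad(\xi\in\operatorname{supp}\pi).$$
Then $|V_{\pi,K}|\le1$ and $0\le\Phi(\pi,K)\le|\pi|\log(1+|\pi|/\tau)$.

The kernel $\Gamma_K(\xi,\xi')=\langle G_\xi,G_{\xi'}\rangle_{L^2(K)}$ defines an operator on $L^2(\pi)$ with the same nonzero eigenvalues as $\rho$. The Gram kernel of $V_{\pi,K}$ is the kernel of $g(\Gamma_K)^2$. Hence
$$\iint\big|\Gamma_K(\xi,\xi')-\langle V_{\pi,K}(\xi),V_{\pi,K}(\xi')\rangle\big|^2\,d\pi\,d\pi\le4\tau|\pi|.\tag{3}$$

A *copy* of a family of vectors is a family in $\ell^2$ with the same inner products. Let $V$ be any copy of $V_{\pi,K}$. We claim two facts.

**(A)** If $K$ is split into equal intervals $K'$, there are copies $V_{K'}$ of $V_{\pi,K'}$ with
$$\mathbb E_{K'}\int|V_{K'}-V|^2\,d\pi\le\mathbb E_{K'}\Phi(\pi,K')-\Phi(\pi,K).$$

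**(B)** If $\operatorname{supp}\pi'\subset\operatorname{supp}\pi$, there is a copy $V'$ of $V_{\pi',K}$ with
$$\int|V'-V|^2\,d\pi'\le\Phi(\pi',K)-\Phi(\pi,K)-\int a\,d(\pi'-\pi).$$
Here $a(\xi)=\langle\phi'(\rho)G_\xi,G_\xi\rangle$ lies in $[0,\log(1+|\pi|/\tau)]$ and does not depend on $\pi'$.

For (A), realize all the families in $L^2(\pi)$ as the rows of the kernels of $g(\Gamma_K)$ and $g(\Gamma_{K'})$. Apply (2). The linear term averages to zero because $\mathbb E\,\Gamma_{K'}=\Gamma_K$. For (B), apply (2) to the original vectors in $L^2(K)$. In both cases, finish by mapping the finite-dimensional ambient space isometrically into $\ell^2$ so that the first family goes to $V$.

**Step 2: the construction.** Let $(x,y)$ be uniformly random. Let $I_s$ be the dyadic interval of length $q^2\ell_s$ containing $x$. Let $K_s$ and $K_s'$ be the dyadic intervals of lengths $q\ell_s$ and $\ell_s/q$ containing $x+y$. Put $\omega_s=(I_s,K_s)$. Let $\mu_s$ be the sum of the conditional laws of $x$ and of $y$ given $\omega_s$; it is a measure of mass $2$ on $\Xi$.

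We recursively define weights $W_s(\xi)\in[1,\sqrt q]$ depending on $\omega_s$, starting with $W_1=1$. Put $\pi_s=W_s\mu_s$ and $V_0=0$. At step $s$, do the following.

- Choose a copy $V_s$ of $V_{\pi_s,K_s}$, depending on $\omega_s$. If $r=s^-$ is zero, choose it arbitrarily. Otherwise apply (A) to $V_r$ to get a copy $U$ of $V_{\pi_r,K_s}$, and then apply (B) to $U$ to get $V_s$.
- Apply (A) to $V_s$ to get a copy $V_s'$ of $V_{\pi_s,K_s'}$.
- Put $\delta_s=|V_s-V_{s^-}|^2+|V_s'-V_s|^2\le8$ and
$$W_{s+1}=\min\{\sqrt q,\ W_s(1+\delta_s/A)\},$$
where $A$ is a large constant multiple of $\mathcal L^2$.

**Step 3: the weights stay small on average.** Write
$$M_s=\mathbb E|\pi_s|,\qquad\Phi_s=\mathbb E\Phi(\pi_s,K_s),\qquad\Phi_{r,s}=\mathbb E\Phi(\pi_r,K_s).$$
Let $1\le r<s\le m+1$. Since $x$ and $x+y$ are independent, $K_s$ is a uniformly random dyadic subinterval of $K_r$ given $\omega_r$. Conditioning further on $K_s$ leaves the law of $x$ unchanged. It changes the law of $y$ by $O(|K_r|/|I_r|)=O(1/q)$ in total variation. So for any function $0\le a(\xi)\le1$ determined by $(\omega_r,K_s)$,
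$$\mathbb E\int aW_r\,d\mu_s=\mathbb E\int a\,d\pi_r+O(q^{-1/2}).\tag{4}$$
Since $W_s\ge W_r$, it follows that
$$-O(q^{-1/2})\le\mathbb E\int a\,d(\pi_s-\pi_r)\le M_s-M_r+O(q^{-1/2}).\tag{5}$$
By (A), (B) and (5), $\Phi_r\le\Phi_{r,s}\le\Phi_s+O(\mathcal Lq^{-1/2})$. For $r=s^->0$ the same facts give
$$\mathbb E\int|U-V_r|^2\,d\pi_s\le\Phi_{r,s}-\Phi_r+4(M_s-M_r)+O(q^{-1/2}),$$
$$\mathbb E\int|V_s-U|^2\,d\pi_s\le\Phi_s-\Phi_{r,s}+O(\mathcal Lq^{-1/2}).$$
Put $\Psi_0=0$ and $\Psi_s=\Phi_s+4M_s+C_1s\mathcal Lq^{-1/2}$, with $C_1$ a large constant. Then $\Psi_s$ increases, and
$$\mathbb E\int\delta_s\,d\pi_s\le2(\Psi_s-\Psi_{s^-})+(\Psi_{s+1}-\Psi_s).$$
For the last term we used $\mathbb E\Phi(\pi_s,K_s')\le\Phi_{s,s+1}$, which follows from (A). When $s^-=0$ we used $|V_s|\le1$.

Sum in $s$, and use (4), the definition of $W_{s+1}$ and $\Psi_{m+1}\lesssim\mathcal LM_{m+1}$. This gives
$$M_{m+1}\le2+O(\mathcal L^2/A)\,M_{m+1}.$$
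Hence $M_{m+1}\le4$.

**Step 4: conclusion.** Define
$$b_s=\sum_{r\in\operatorname{ch}(s)}1_{W_r(y)<\sqrt q}\,(V_r-V_{r^-})(y),\qquad\beta_s=1_{W_s(y)<\sqrt q}\,(V_s'-V_s)(y).$$
Define $c_s,\gamma_s$ in the same way with the label $x$.

The sum of $\delta_s$ over those $s$ with $W_s<\sqrt q$ is $O(A\mathcal L)$, which gives property 2. Property 3 holds because $b_s$ depends only on $(y,\omega_s)$, and $\beta_s$ only on $(y,\omega_s,K_s')$.

For property 1, fix $|t|\le4\ell_s$. Outside a set of measure $O(q^{-1/2})$, the following all hold:

- the points $(x,y)$, $(x+t,y)$ and $(x,y+t)$ have the same $\omega_s$;
- $W_s(x),W_s(y)<\sqrt q$;
- $K_s-y\subset I_s$.

On this good set,
$$\langle(b_s+\beta_s)(x+t,y),(c_s+\gamma_s)(x,y+t)\rangle=\langle V_{\pi_s,K'}(y),V_{\pi_s,K'}(x)\rangle,$$
where $K'$ is the dyadic interval of length $\ell_s/q$ containing $x+y+t$.

The law of $(x,y)$ given $\omega_s$, restricted to the good set, is at most $q\,\pi_s\otimes\pi_s$. There are $q^2$ possible intervals $K'$. By (3), replacing the right side above by $\Gamma_{K'}(y,x)$ causes a mean square error $O(q^3\tau\sqrt q)$, which is negligible. Finally, the Lipschitz bound on $\theta$ gives
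$$\int\theta(t)\Gamma_{K'}(y,x)\,dt=S[\theta](B,C)(x,y)+O(1/q).\qquad\square$$

Write $\tilde b_s=b_s+\beta_s$ and $\tilde c_s=c_s+\gamma_s$.

**Lemma 4.** Let $\theta_s$ be mean-zero kernels of scale $\ell_s$. There are tame functions $B',C'$ and tame sequences $(B_s),(C_s)$ such that, as functions of $x\in\mathbb T^3$ and uniformly in $y\in\mathbb T^3$,
$$\int\theta_s(h)\langle\tilde b_s(x+he),\tilde c_s(x+y+he')\rangle\,dh\approx\langle B_s(x),C'(x+y)\rangle+\langle B'(x),C_s(x+y)\rangle .$$
Moreover $B'$ and $\sum B_s$ are $\ell_{m+1}$-slow along $e$, and $C'$ and $\sum C_s$ are $\ell_{m+1}$-slow along $e'$.

*Proof.* By Lemma 3(3), we may drop the shifts by $h$ in $b_s$ and $c_s$. The term $\langle b_s,c_s\rangle$ then integrates to zero. Three terms remain.

For each $r\le m$, give $C'(x)$ the two components
$$(c_r-c_{r^-})(x)\in\ell^2,\qquad\big(\gamma_r(x+he')\big)_h\in L^2(|\theta_r|\,dh;\ell^2).$$
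Give $B_s(x)$ the corresponding components
$$1_{r\in\operatorname{ch}(s)}\int\theta_s(h)\beta_s(x+he)\,dh,\qquad1_{r=s}\big(\operatorname{sgn}\theta_s(h)\,\beta_s(x+he)\big)_h .$$
Their inner product is the sum of the $(\beta_s,c_s)$ and $(\beta_s,\gamma_s)$ terms. Define $B',C_s$ symmetrically, omitting the second components, to obtain the $(b_s,\gamma_s)$ term.

Slowness follows from Lemma 3(3). Tameness follows from Lemma 3(2) and the following classical inequalities, for Hilbert-valued functions on $\mathbb T$ and $p\ge4$:
$$\Big\|\sum\theta_s*f_s\Big\|_p+\Big\|\Big(\sum|\theta_s|*|f_s|^2\Big)^{1/2}\Big\|_p\lesssim p\,\Big\|\Big(\sum|f_s|^2\Big)^{1/2}\Big\|_p .$$
The first bound is the Hilbert-valued Calderón–Zygmund theorem. The second follows by duality from the maximal inequality on $L^{(p/2)'}$. $\square$

**Corollary 5.** Let $B,C$ be tame. Let $\Theta$ be a sum of mean-zero kernels, one for each dyadic scale in $[\ell_m,\ell_1]$. Then $S[\Theta](B,C)\Subset\mathcal F_{e,e'}(\ell_{m+1})$.

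*Proof.* Truncate and normalize $B,C$. Split the scales into $O(\mathcal L)$ chains of length at most $m$. On each chain, Lemma 3(1) and Lemma 4 with $y=0$ give $\langle\sum B_s,C'\rangle+\langle B',\sum C_s\rangle$ up to a negligible error. Truncate these four tame functions. $\square$

A single scale needs no cancellation. Let $n\in\{2,3\}$, let $v_1,\dots,v_n$ be part of a basis of $\mathbb Z^3$, and let $\theta$ have dyadic scale $\ell$. Choose a homomorphism $\mathbb T^3\to\mathbb T$ sending each $tv_j$ to $t$. Let $\sigma(x)\in[0,\ell/q)$ be its value modulo $\ell/q$. For $|g_j|\le1$, a change of variable gives
$$\int\theta(t)\prod_jg_j(x+tv_j)\,dt=\int\theta(t)\prod_jg_j\big(x+(t-\sigma(x))v_j\big)\,dt+O(1/q).\tag{6}$$
The $j$th factor on the right is $q^{-10}\ell$-slow along $v_j$, because it is unchanged unless $\sigma$ wraps around. For $n=2$ the product may be an inner product.

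Put $\psi_s=\ell_s^{-1}\psi(\cdot/\ell_s)$.

**Lemma 6.** Let $(B_s)$ and $C$ be tame, and let $|\epsilon_s|\le1$. Let $\theta_s$ be kernels of scale $\ell_s$, not necessarily of mean zero. Then both
$$\sum_{s<s'}S[\epsilon_{s'}\psi_{s'}](B_s,C)\qquad\text{and}\qquad\sum_sS[\theta_s](B_s,C)$$
are $\Subset\mathcal F_{e,e'}(\ell_{m+1})$.

*Proof.* The first claim follows from (RM) and Corollary 5. For the second, let $\Delta_s(t)=\ell_s^{-1}(1-|t|/\ell_s)_+$ and $\bar\theta_s=\int\theta_s$. Write
$$\theta_s=(\theta_s-\bar\theta_s\Delta_s)+\bar\theta_s\sum_{s<s'\le m}(\Delta_{s'-1}-\Delta_{s'})+\bar\theta_s\Delta_m .$$
Each $\Delta_{s'-1}-\Delta_{s'}$ telescopes into mean-zero kernels of dyadic scales in $[\ell_{s'},\ell_{s'-1})$. So (RM) and Corollary 5 handle the first two terms. The last contributes $S[\Delta_m](\sum\bar\theta_sB_s,C)$, which is handled by truncation and (6). $\square$

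## 4. The tetrahedral operator preserves structure

Fix $|F_2|,|F_3|\le1$ and put $d_j=e_j-e_1$ for $j=2,3$. Consider the operators
$$T_sF(x)=\int\psi_s(t)F(x+te_1)F_2(x+te_2)F_3(x+te_3)\,dt,$$
$$T_s^*F(x)=\int\psi_s(t)F(x-te_1)F_2(x+td_2)F_3(x+td_3)\,dt .$$

Let $\mathcal A_s$ be the closed convex hull in $L^2$ of the products $uf$, where $|u|\le1$, $u$ is $\ell_s$-slow along $e_1$, and $f\in\mathcal F_{d_2,d_3}(\ell_s)$. Define $\mathcal A_s'$ in the same way with $\mathcal F_{e_2,e_3}$. These sets are symmetric, increase with $s$, and consist of functions bounded by $1$.

Replacing $(e_1,e_2,e_3)$ by $(-e_1,d_2,d_3)$ exchanges $(T_s,\mathcal A_s)$ with $(T_s^*,\mathcal A_s')$. So every statement below has an adjoint version.

For an interval of indices $[i,j)$ and coefficients $|\epsilon_s|\le1$, put
$$T=\sum_s\epsilon_sT_s,\qquad\mathcal C=\frac12\sum_s\epsilon_s^2T_s^*T_s+\sum_{s<s'}\epsilon_s\epsilon_{s'}T_{s'}^*T_s,$$
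with all indices in $[i,j)$. Thus $\|TF\|_2^2=2\langle\mathcal CF,F\rangle$.

**Proposition 7.**

(a) If $|F|\le1$ and $s<j$, then $T_s^*F\Subset\mathcal A_j$.

(b) If $X\in\mathcal A_i$, then $TX\Subset\mathcal A_j'$.

(c) If $X\in\mathcal A_i$, then $\mathcal CX\Subset\mathcal A_j$.

*Proof.* Part (a) follows from (6). For the other parts, we may assume by convexity that $X=u\langle v,w\rangle$. We apply §3 to the chain $(\ell_s)_{i\le s<j}$. Slowness gives
$$T_sX\approx u\,S[\psi_s](vF_2,wF_3),$$
with $(e,e')=(e_2,e_3)$. So Corollary 5 proves (b).

For (c), apply Lemma 3 to $vF_2$ and $wF_3$. Put $\Theta_s=\frac12\epsilon_s\psi_s+\sum_{s'>s}\epsilon_{s'}\psi_{s'}$. Write the integration variable of $T_s$ as $t+h$. Using the slowness of $u$ again, we get
$$\mathcal CX(x)\approx u(x)\sum_s\epsilon_s\iint\Theta_s(t)\psi_s(t+h)\,\langle\tilde b_s(x+td_2+he_2),\tilde c_s(x+td_3+he_3)\rangle\,F_2(x+td_2)F_3(x+td_3)\,dh\,dt .$$

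Expand $t\mapsto\varphi(t/2)\psi(t+h)$ in a Fourier series on $[-2,2]$. This gives
$$\psi(t+h)=\sum_{n\ge1}n^{-4}\,\Omega_n(t)\,\theta^n(h)\qquad(|t|\le1).$$
Here each $\Omega_n$ is a sine or cosine of frequency $O(n)$. The $\theta^n$ are kernels of scale $1$, uniformly in $n$. They have mean zero because $\psi$ does.

For each $n$, apply Lemma 4 to the $h$-integral, with the kernels $\ell_s^{-1}\theta^n(\cdot/\ell_s)$. Up to a negligible error, the coefficient of $n^{-4}u$ becomes
$$\sum_s\epsilon_s\,S\big[\Theta_s\Omega_n(\cdot/\ell_s)\big](B_sF_2,\,C'F_3)$$
plus a symmetric term. Here $S$ now has the directions $(d_2,d_3)$. Up to an error with $L^1$ norm $O(nq^{-10})$,
$$\Theta_s\Omega_n(\cdot/\ell_s)=\tfrac12\epsilon_s\psi_s\Omega_n(\cdot/\ell_s)+\Omega_n(0)\sum_{s'>s}\epsilon_{s'}\psi_{s'} .$$
The first term is $n$ times a kernel of scale $\ell_s$. By Lemma 6, the coefficient divided by $n$ is $\Subset\mathcal F_{d_2,d_3}(\ell_j)$, uniformly in $n$. Since $\sum n^{-3}<\infty$, part (c) follows. $\square$

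## 5. Induction on scales

We may assume that $m$ is large. Let $D(n,H)$ be $1$ plus the supremum of $|\langle TF,F'\rangle|$ over all intervals of at most $n$ indices in $[1,m]$, all coefficients, and all $F,F'$ with
$$\|F\|_2,\|F'\|_2\le1,\qquad|F|,|F'|\le H.$$

**Proposition 8.** Let $H\ge m$ and $q\ge H^{C_2}$, with $C_2$ a large absolute constant. For positive integers $L,n$,
$$D(Ln,H)\le P\,\big(L+D(n,H^7)\big).$$

*Proof.* **Decomposition.** Put $\|R\|_{(s)}=\sup_{X\in\mathcal A_s}\langle X,R\rangle$. For integers $\nu\ge0$, let $R_{s,\nu}$ be the nearest point to $F$ in the closed convex set $\{R\in L^2:\|R\|_{(s)}\le2^{-\nu}\}$. Put $X_{s,\nu}=F-R_{s,\nu}$. Both functions have $L^2$ norm at most $1$, and $X_{s,0}=0$.

For every $R$ in that convex set, $\langle X_{s,\nu},R\rangle\le\langle X_{s,\nu},R_{s,\nu}\rangle\le1$. The bipolar theorem therefore gives $X_{s,\nu}\in2^\nu\mathcal A_s$. The convex sets shrink as $s$ grows, so
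$$\|X_{j,\nu}-X_{i,\nu}\|_2^2\le\|X_{j,\nu}\|_2^2-\|X_{i,\nu}\|_2^2\qquad(i<j).\tag{7}$$
The pieces $Z_{s,\nu}=X_{s,\nu}-X_{s,\nu-1}=R_{s,\nu-1}-R_{s,\nu}$ satisfy
$$Z_{s,\nu}\in2^{\nu+1}\mathcal A_s,\qquad\|Z_{s,\nu}\|_{(s)}\le2^{2-\nu},\qquad\|Z_{s,\nu}\|_2\le2.\tag{8}$$
Decompose $F'$ in the same way using $\mathcal A_s'$, and mark its pieces with primes.

Choose $J$ with $mH\le2^J<2mH$. We use only levels $\nu\le2J$, and $J\lesssim\mathcal L$. Since $q\ge H^{C_2}$, a negligible error multiplied by $m2^{2J}$ is $O(1)$.

Split the given interval into at most $L$ blocks of at most $n$ indices. For a block $I=[i,j)$, put
$$Y_\nu=Z_{i,\nu}-Z_{j,\nu},\qquad y_I=m^{-1}+\max_\nu\|Y_\nu\|_2+\max_\nu\|Y_\nu'\|_2 .$$
By (7), $\sum_Iy_I^2\lesssim J$. Write $D=D(n,H^7)$. It is enough to show that the operator $T$ of the block $I$ satisfies
$$|\langle TF,F'\rangle|\le P(1+y_I^2D).\tag{9}$$

**The norm of $T$ on one piece.** Let $N(G)=\sup_{|\epsilon_s|\le1}\|\sum_{s\in I}\epsilon_sT_sG\|_2$. We first claim that
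$$N(Y_\nu)\le y_ID.$$
Indeed, if $\|TY_\nu\|_2>y_I$, test the definition of $D$ on $Y_\nu/y_I$ and $TY_\nu/\|TY_\nu\|_2$. Both are bounded pointwise by $O(m^22^{2J})\le H^7$.

Next, for any choice of coefficients,
$$\|TZ_{i,\nu}\|_2^2=2\langle\mathcal CZ_{i,\nu},Z_{j,\nu}\rangle+2\langle\mathcal CZ_{i,\nu},Y_\nu\rangle .$$
The first term is at most $P$, by Proposition 7(c) and (8). The second is at most $P\,N(Z_{i,\nu})N(Y_\nu)$, by (RM). Take the supremum over the coefficients and solve the quadratic inequality. This gives $N(Z_{i,\nu})\le P(1+y_ID)$. Hence
$$\|TZ_{j,\nu}\|_2\le P(1+y_ID),\qquad\text{and likewise}\qquad\|T^*Z'_{j,\nu}\|_2\le P(1+y_ID).\tag{10}$$

**Pairs of pieces.** If $\nu\le\nu'$, write
$$\langle TZ_{j,\nu},Z'_{j,\nu'}\rangle=\langle TZ_{i,\nu},Z'_{j,\nu'}\rangle-\langle Y_\nu,T^*Z'_{j,\nu'}\rangle .$$
The first term has size at most $P$, by Proposition 7(b) and (8). The second has size at most $Py_I(1+y_ID)$, by (10). If $\nu>\nu'$, use the adjoint argument. Summing over $O(J^2)$ pairs gives
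$$|\langle TX_{j,J},X'_{j,2J}\rangle|\le P(1+y_I^2D).$$

**Remainders.** Proposition 7(a) and its adjoint version give
$$|\langle TR_{j,J},F'\rangle|\le PmH2^{-J}+O(1),\qquad|\langle TX_{j,J},R'_{j,2J}\rangle|\le Pm2^{J}2^{-2J}+O(1).$$
Both are at most $P$. This proves (9). $\square$

From now on, $\Lambda$ denotes the tetrahedral form on $\mathbb T^3$ whose kernel is a sum of at most $m$ consecutive dyadic dilates of $\psi$.

**Corollary 9.** Let $A\ge1$ and $\varepsilon>0$. Suppose all the scales in $\Lambda$ are sufficiently small in terms of $m,A,\varepsilon$. If
$$\|F_0\|_2,\|F_1\|_2\le1,\qquad|F_0|,|F_1|\le m^A,\qquad|F_2|,|F_3|\le1,$$
then $|\Lambda(F_0,\dots,F_3)|\lesssim_{A,\varepsilon}m^\varepsilon$. The same holds for any permutation of the four slots.

*Proof.* Fix an integer $a>1/\varepsilon$. Take $L=\lceil m^{1/a}\rceil$, and let $q$ be a power of $2$ comparable to $m^{C_2A7^a}$. Since $D(1,\cdot)\lesssim1$, applying Proposition 8 $a$ times gives
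$$D(m,m^A)\lesssim_{A,a}m^{1/a}(\log m)^{O(a)}.$$
Now split the scales into $O(\mathcal L)$ chains. The slots are symmetric, because the edges at any vertex of the simplex $\{0,e_1,e_2,e_3\}$ form a basis of $\mathbb Z^3$. $\square$

## 6. Proofs of the theorems

We use the following **interpolation remark**. Fix $\vartheta\ge0$. Consider the tuples $(1/p_j)$ at which a bound $O(m^{\vartheta+\varepsilon})$ holds for every $\varepsilon>0$. They form a convex, relatively closed subset of the open simplex. Convexity is multilinear Riesz–Thorin interpolation. Closedness follows by interpolating, with small weight, against the trivial bound.

### The tetrahedral form

Let all $p_j>2$, and let $|F_j|\le1_{E_j}$ on $\mathbb T^3$. Order the slots so that the measures $\eta_j=|E_j|$ satisfy $0<\eta_0\le\dots\le\eta_3$. We claim that
$$|\Lambda(F)|\lesssim m^{2\varepsilon}\prod_j\eta_j^{1/p_j}.\tag{11}$$
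Put $\delta=m^{-p_3}$. If $\eta_0<\delta\eta_3$, the trivial bound $O(m\eta_0)$ suffices.

Otherwise let $n=\lceil1/\eta_3\rceil$, so that $n\eta_0\ge\delta$. Put
$$\tilde F_j=\sum_{a=1}^n\sigma_{j,a}F_j(\cdot+x_a).$$
Here the $x_a$ are uniform in $\mathbb T^3$, the $(\sigma_{j,a})_{j=0}^3$ are uniform among sign vectors with product $1$, and all these choices are independent. Then
$$\mathbb E\Lambda(\tilde F)=n\Lambda(F),\qquad\mathbb E\|\tilde F_j\|_2^2\le n\eta_j,\qquad\mathbb Ee^{|\tilde F_j(x)|}\le e^4 .$$
Truncate each $\tilde F_j$ at a large constant multiple of $\log m$. By the exponential moment and the trivial $L^4$ bound, this changes $\mathbb E\Lambda(\tilde F)$ by $O(\delta)$. Divide the first two functions by $\|\tilde F_j\|_2+\delta$, divide the last two by the truncation height, and apply Corollary 9. We obtain
$$n|\Lambda(F)|\lesssim m^\varepsilon(\log m)^2(\sqrt{n\eta_0}+\delta)(\sqrt{n\eta_1}+\delta)+\delta\lesssim m^{2\varepsilon}n\sqrt{\eta_0\eta_1}.$$
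This implies (11), since every $1/p_j\le1/2$.

Multilinear Marcinkiewicz interpolation turns (11) into strong bounds in the open range $2<p_j<\infty$. For compactly supported functions on $\mathbb R^3$, dilate by a power of $2$ until the supports and all the scales are tiny, and regard the form as one on $\mathbb T^3$. Density and the interpolation remark then give the first assertion of Theorem 2.

To deduce the same bound for $H_3$, take
$$F_j(x)=f_j(\alpha\cdot x)\,1_{[-N,N]^2}(x'),$$
where $(\alpha\cdot x,x')$ are linear coordinates on $\mathbb R^3$, and let $N\to\infty$.

### Raising the degree

Let $v_1,\dots,v_n$ be vectors in a Euclidean space. Write $\psi^{(i)}=2^{-i}\psi(2^{-i}\cdot)$, where $i$ ranges over at most $m$ consecutive integers. Put
$$U_i(x)=\int\psi^{(i)}(t)\prod_{j=1}^nF_j(x+tv_j)\,dt,\qquad\Theta_i=\sum_{i'\le i}\psi^{(i')},\qquad G_j^h=F_j\,F_j(\cdot+hv_j).$$
Then $\|\sum U_i\|_2^2\le2\sum_i|Q_i|$, where
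$$Q_i=\sum_{i'\le i}\langle U_i,U_{i'}\rangle=\iint\psi^{(i)}(t+h)\Theta_i(t)\int\prod_{j=1}^nG_j^h(x+tv_j)\,dx\,dt\,dh.$$

Suppose that the forms $\iint\Theta_i(t)\prod_{j=1}^nG_j(x+tv_j)\,dx\,dt$, which have degree $n-1$, have norm at most $\Gamma\ge1$ on $\prod L^{r_j}$, where $\sum1/r_j=1$. Replace $\psi^{(i)}(t+h)$ by $\psi^{(i)}(h)$. Since $|\Theta_i(t)|\lesssim1/|t|$, the error kernel is $O(4^{-i})$, and it is supported where $|t|,|h|\le2^{i+1}$. Hölder's inequality handles it. Thus
$$|Q_i|\lesssim\Gamma\,2^{-i}\int_{|h|\le2^{i+1}}\prod_j\|G_j^h\|_{r_j}\,dh.\tag{12}$$

**Proof of Theorem 2.** Take $v_j=e_j$. On each hyperplane $x_1+\dots+x_n=\text{const}$, the lower form is a simplex form of degree $n-1$. By Hölder's inequality it obeys the same bounds. Since $\|G_j^h\|_{r_j}\le\|F_j\|_{2r_j}^2$, inequality (12) bounds $\Lambda_n$ by $O((m\Gamma)^{1/2})$ at the exponents $(2,2r_1,\dots,2r_n)$. So the power saved is halved at each step. Induction from $n=3$, symmetry of the slots and the interpolation remark complete the proof. $\square$

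**Proof of Theorem 1.** We first treat the range where all $p_j\ge2$, by induction on $k$ for all choices of slopes. The case $k=3$ was proved above. Let $k\ge4$ and $p_0=2$, and take $v_j=\alpha_j$. Since $\sum_{j\ge1}1/p_j=\frac12$, we can choose $2<r_j<p_j$ with $\sum_{j\ge1}1/r_j=1$.

In deriving (12), split $G_1^h$ over intervals $I$ of length $2^i$. The other functions may then be restricted to a fixed dilate $I^*$ of $I$. By Hölder's inequality in $h$, and because $\alpha_j\ne0$,
$$2^{-i}\int_{|h|\le2^{i+1}}\prod_j\|G_j^h\|_{L^{r_j}(I^*)}\,dh\lesssim\int_I\prod_j(M_{r_j}f_j)^2 .$$
Here $M_rf=(M|f|^r)^{1/r}$, and $M$ is the Hardy–Littlewood maximal operator. Summing over $I$ and $i$ gives
$$\Big\|\sum_iU_i\Big\|_2^2\lesssim m\Gamma\prod_j\|f_j\|_{p_j}^2.\tag{13}$$
By induction $\Gamma\lesssim m^{1-2^{4-k}+\varepsilon}$, which proves the bound for $p_0=2$.

Translating the slopes lets any slot play the role of slot $0$. The interpolation remark then covers all tuples with every $p_j\ge2$.

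If some $p_j<2$, interpolate between two bounds. The first, with weight $\kappa=2-2/p_j$, is the bound just proved with exponent $2$ in slot $j$. The second is the trivial bound with $L^1$ in slot $j$ and $L^\infty$ elsewhere. This gives the stated exponent.

Finally, let $\alpha_j=j$ and $p_0=2$. By [H, Theorem 1.1], which builds on [O2], the principal-value trilinear Hilbert transform maps $L^{r_2}\times L^{r_3}\times L^{r_4}$ to $L^{r_1'}$ whenever $2<r_j<\infty$ and $\sum_{j=1}^41/r_j=1$. Each cutoff $\varphi(2^{-i}t)$ is a superposition, of bounded total mass, of the functions $e^{\mathrm i\xi t}=e^{\mathrm i\xi(x+t)}e^{-\mathrm i\xi x}$. So the same bound holds uniformly for the kernels $\Theta_i$. For $k=4$ we may therefore take $\Gamma=O(1)$ in (13).

For $k\ge5$, choose $r_1=2$, and choose $1/r_2,\dots,1/r_k$ proportional to $1/p_2,\dots,1/p_k$ with sum $\frac12$. Then $r_j<p_j$ for all $j$, and the lower form again has consecutive integer slopes. Induction using (13) gives $O(m^{1-2^{3-k}})$. $\square$
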